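\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks[2]
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exm}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Rv}{\mathcal{R}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}
\title{The Boltzmann Limit of Dilute Stochastic Hard Spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This work concerns $N$ particles that move freely on a torus. Two particles that pass within distance $\eps$ collide with a probability of order $p=1/(N\eps^{d-1})$. Rezakhanlou derived the Boltzmann equation from this model when $p=\eps^\alpha$ with $\alpha\ge1$, which left open the dilute range $0<\alpha<1$. We treat every $p$ that tends to zero, however slowly. First, for all data of finite entropy and for all times, every limit of the empirical measures is shown to be a renormalized solution. Next, for as long as a suitably bounded solution exists, all but $o(N)$ particles are coupled exactly with an independent sample from it. This gives propagation of chaos in total variation. Both proofs use couplings that are stopped, one cluster at a time, at a first disagreement. The paper ends with the examples of spheres and of collision cells.

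\medskip\noindent{\bf Keywords.} Boltzmann equation, stochastic hard spheres, renormalized solution, propagation of chaos, state-dependent switching, coupling.

\medskip\noindent{\bf Mathematics Subject Classification.} 82C40, 60K35, 35Q20.

\medskip\noindent{\bf Short Title.} Dilute Stochastic Hard Spheres
\end{abstract}

\section{Introduction}
Deriving the Boltzmann equation from a particle system is a central problem of kinetic theory. For $N$ hard spheres of diameter $\eps$, with $N\eps^{d-1}$ of order one, Lanford \cite{La} did so for a short time. Deng, Hani, and Ma \cite{DHM} extended his theorem to the lifespan of a regular solution. For general data, the only global solutions known are the renormalized solutions of DiPerna and Lions \cite{DL}, and these have not been derived from deterministic hard spheres.

Much attention has therefore been paid to models with random collisions, which also underlie the simulation of rarefied gases. For the spatially homogeneous theory, see \cite{MM} and the references therein. In the inhomogeneous models, particles interact within a distance $\eps$. With $\eps$ fixed, the limit is a mollified equation \cite{Ce,GM,Wa}. If $\eps$ tends to zero slowly enough, regular solutions of the Boltzmann equation can be recovered \cite{PWZ}. The work closest to ours is that of Rezakhanlou \cite{Re}; see also \cite{RV}. There, particles that meet collide with a probability of order $\eps^\alpha$, and $N\eps^{d+\alpha-1}$ is constant. Convergence to renormalized solutions is proved for $\alpha\ge1$, that is, when $N\eps^d$ is bounded below. The scaling of hard spheres is $\alpha=0$. For $0<\alpha<1$ the gas is dilute: a typical particle has no neighbor within range, and its collision rate consists of short, high bursts. To the best of our knowledge, this range has remained open.

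This paper settles it. We only assume that $\eps\to0$ and $N\eps^{d-1}\to\infty$, so the scaling may be arbitrarily close to that of hard spheres. Theorem \ref{thm:ren} gives convergence to renormalized solutions, for all times and all data of finite entropy. Theorem \ref{thm:chaos} gives much more when the equation has a solution bounded by a function of the velocity with four moments. The particles then coincide, up to $o(N)$ exceptions, with an independent sample from that solution. No smoothness, lower bound, or Gaussian decay is required.

Our starting point is an idea of Nguyen, Yin, and Zhu \cite{NYZ}, who study diffusions whose switching rates depend on the continuous state. They couple two copies and stop at the first time that the discrete components differ. Before that time the copies are easy to compare. The chance of a disagreement is an integral of jump rates, and after it only moment bounds are used. Our model has the same structure, since the velocities switch at rates that depend on the positions. With many particles a first disagreement occurs almost at once, so we attach such a time to each small cluster of particles instead. Comparing the systems with and without one cluster controls rapid repeated collisions, which is needed for both theorems. Comparing the system with a reference evolution gives the second theorem.

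Several other ingredients are borrowed. Entropy bounds, superexponential estimates in equilibrium, and velocity averaging \cite{GLPS} are used for this model in \cite{Re}. Identifying the gain term through two opposite inequalities follows \cite{DL}. The estimate in Theorem \ref{thm:chaos} is a particle analogue of the weak--strong stability of Lions \cite{Li}, and Lemma \ref{lem:stein} is a form of Stein's method \cite{BB,DST}.

We proceed as follows. Section \ref{sec:for} formulates the model. Section \ref{sec:est} collects the estimates in equilibrium. Section \ref{sec:ren} proves convergence to renormalized solutions, and Section \ref{sec:fur} proves propagation of chaos. Section \ref{sec:exm} applies the results to two standard choices of the interaction.

\section{Stochastic Hard Spheres}\label{sec:for}
Let $d\ge2$, let $\T^d$ be the unit torus, and write $z=(x,v)$ for a point of $E=\T^d\times\R^d$. Put $\jb v=(1+|v|^2)^{1/2}$, $\Theta_sz=(x+sv,v)$, and $\|g\|_k=\int\jb v^k|g|\,dz$. Let $dn$ be the uniform probability on the unit sphere. A collision with parameter $n$ replaces $(v,v_*)$ by
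$$v'=v-((v-v_*)\cdot n)n,\qquad v_*'=v_*+((v-v_*)\cdot n)n .$$
The particles $z_i(t)=(x_i(t),v_i(t))$, $1\le i\le N$, move freely between collisions. Each unordered pair collides with parameter in $dn$ at rate
\begin{equation}\label{rate}
N^{-1}K(x_i,x_j,dn)\,B(v_i-v_j,n).
\end{equation}
Let $M(dz)=(2\pi)^{-d/2}e^{-|v|^2/2}dz$; we also write $M$ for its density. The following conditions are assumed throughout.
\begin{itemize}
\item[(A1)] $B(u,n)$ is continuous, depends only on $|u|$ and $|u\cdot n|$, and $0\le B\le B_0\jb u$.
\item[(A2)] $K=K_\eps$ is a nonnegative kernel, symmetric in $(x,y)$, with $\int K(x,y,dn)\,dy=dn$ for each $x$. Its total mass satisfies $K(x,y)\le K_0\eps^{-d}\1_{\{|x-y|\le\eps\}}$.
\item[(A3)] $\eps=\eps_N\to0$ and $p_N:=1/(N\eps^{d-1})\to0$.
\item[(A4)] The initial law $P_N$ has relative entropy $H(P_N|M^{\otimes N})\le C_0N$.
\end{itemize}
We drive each pair by its own Poisson random measure on $\R_+^2$ with Lebesgue intensity. An atom $(s,y)$ produces a collision if $y$ is less than the total mass of \eqref{rate} at time $s-$, and then $y$ and the two states determine $n$. The same rule defines the motion of any finite number of particles, with $N$ as a parameter. The quantity $\En=\sum_i\jb{v_i}^2$ is conserved, so there is no explosion.

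The Boltzmann equation is
\begin{equation}\label{BE}
\partial_tf+v\cdot\nabla_xf=Q(f)=Q^+(f)-Q^-(f),
\end{equation}
where $Q^-(f)=f\,\nu[f]$ and
$$Q^+(f)=\iint Bf(x,v')f(x,v_*')\,dn\,dv_*,\qquad \nu[f]=\iint Bf(x,v_*)\,dn\,dv_* .$$
A \emph{renormalized solution} is a nonnegative $f\in C([0,T];L^1(E))$ with bounded energy and entropy such that $Q^\pm(f)/(1+f)$ are locally integrable and $(\partial_t+v\cdot\nabla_x)\log(1+f)=Q(f)/(1+f)$ in distributions. For a function $g_r$ attached to time $r$, we write $g_r^\sharp=g_r\circ\Theta_r$.

For fixed $n$, a collision is an involution that preserves $dv\,dv_*$, the energy, and $B$. Hence the process started from $M^{\otimes N}$ is stationary. Its law $\QQ$ is also invariant under reversal of time and velocities. By (A4), $\E\En\le CN$, and the event $\Omega_L=\{dP_N/dM^{\otimes N}\le e^{LN},\ \En\le LN\}$ satisfies, for $L\ge1$ and any event $A$ of the process,
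\begin{equation}\label{ent}
\PP(\Omega_L^c)\le C/L,\qquad \PP(A\cap\Omega_L)\le e^{LN}\,\QQ(A\cap\{\En\le LN\}).
\end{equation}

We often use $B\le C\jb v\jb{v_*}$ and $\jb{v'}\le\jb v\jb{v_*}$. For two particles in free flight, set
\begin{align*}
\kappa(z,z_*;dr,dn)&=K(x+rv,x_*+rv_*,dn)B(v-v_*,n)\,dr,\\
k_s(z,z_*)&=\int_0^sK(x+rv,x_*+rv_*)\,dr .
\end{align*}
They come within range at most $C(1+s|v-v_*|)$ times before $s$, each time for a duration at most $2\eps/|v-v_*|$. Thus
\begin{equation}\label{k1}
\int k_s(z,z_*)\,dx_*=s,\qquad k_s(z,z_*)\le C\eps^{1-d}\big(s+|v-v_*|^{-1}\big).
\end{equation}
Since $d\ge2$, it follows that
\begin{equation}\label{k2}
\sup_z\frac1N\int_{|v_*|\le R}k_s(z,z_*)^2dz_*\le C_{R,s}\,p_N\to0 .
\end{equation}

Finally, $\Pi(g)$ denotes a Poisson point process with intensity $g(z)dz$. The Mecke formula \cite[Theorem 4.4]{LP} says that, for $G\ge0$, the expected sum of $G(z_1,\dots,z_k,\Pi(g))$ over ordered tuples of distinct points equals
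$$\int\E\, G\Big(z_1,\dots,z_k,\Pi(g)+\sum_i\delta_{z_i}\Big)\prod_ig(z_i)\,dz_i .$$

\section{Estimates in Equilibrium}\label{sec:est}
This section has two parts. The first rules out rapid repeated collisions. The second prepares the computation of the rate of the remaining ones.

\subsection{Repeated Collisions}
Fix an interval $I=(a,b]$. At time $s\in I$, join two particles by one edge for each collision between them in $(a,s]$. The components of this graph are the \emph{clusters}. A cluster is \emph{small} if it has at most one edge, so that it is a single particle or a pair.

Divide $I$ into $J$ equal \emph{slots}. A collision is \emph{plain} if neither particle has collided earlier in the same slot, and \emph{repeated} otherwise. Let $Y(I,J)$ be the largest number of particles that collide in one slot. Let $Z(I,J)$ be the number of repeated collisions involving a particle whose cluster was small just before. After such a collision the cluster is no longer small, so $Z$ is at most the number of particles.

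\begin{lem}\label{lem:rep}
Let $\gamma>0$ and $L\ge1$. For all large $J$, and then all large $N$,
$$\QQ\{Y(I,J)+Z(I,J)\ge\gamma N,\ \En\le LN\}\le e^{-2LN}.$$
\end{lem}

\begin{proof}
Take $I=(0,\delta]$ and $h=\delta/J$; constants may depend on $\delta$. Let $\bar\QQ$ be the law of the stationary process started from $\Pi(NM)$, with expectation $\bar\E$. There are exactly $N$ particles with probability at least $1/(3\sqrt N)$. So it suffices to bound the $\bar\QQ$-probability by $(J+1)e^{-3LN}$.

\emph{Step 1: inserting a cluster.} Fix $j\in\{0,1\}$. At time $s$, call a cluster and its particles \emph{hidden} if the cluster has at most $j$ edges, and \emph{revealed} otherwise. Let $\Rv_s$ record the trajectories and collisions on $[0,s]$ of the particles revealed at time $s$. It determines $\Rv_r$ for $r\le s$.

A single is described by its initial state $z$, and a pair by $(z,z_*,r,n)$. For a density $\varphi$, define a measure $\m^\varphi$ on small clusters by
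\begin{equation}\label{mphi}
N\varphi(z)\,dz\ \text{ on singles},\qquad \tfrac N2\varphi(z)\varphi(z_*)\kappa(z,z_*;dr,dn)\,dz\,dz_*\ \text{ on pairs}.
\end{equation}
Let $\m_s$ be the restriction of $\m^M$ to singles and, if $j=1$, to pairs with $r\le s$. We claim that for $G\ge0$, with the sum over distinct clusters hidden at time $s$,
\begin{equation}\label{insert}
\bar\E\sum_{c_1,\dots,c_k}G(c_1,\dots,c_k,\Rv_s)\le\bar\E\int G(c_1,\dots,c_k,\Rv_s)\,d\m_s^{\otimes k}.
\end{equation}
By the Mecke formula, the left side is computed by inserting the particles of $c_1,\dots,c_k$ into $\Pi(NM)$. Run the systems with and without them, using the same Poisson measures for the original pairs. Let $\tau$ be the first collision time of an inserted particle with an original one. The original particles have the same trajectories in both systems before $\tau$.

The inserted particles can form the clusters $c_1,\dots,c_k$ only if $\tau>s$, and then $\Rv_s$ is the same in both systems. Each inserted pair must also have a collision at $(dr,dn)$ along its free trajectories. This has probability at most $N^{-1}\kappa(z,z_*;dr,dn)$, independently of the other pairs and of the system without insertion. Dropping all other requirements gives \eqref{insert}.

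Collisions preserve $M(z)M(z_*)\,dz\,dz_*$. So under $\m_s$ the states at time $s$ have the following densities.
\begin{itemize}
\item[(i)] A single has density $NM$.
\item[(ii)] A member of a pair that collided in a given time interval of length $l$ has density at most $CNl\jb vM$.
\item[(iii)] By \eqref{k1}, the two members of a pair have joint density at most
$$CN\eps^{1-d}(1+|v-v_*|^{-1})\jb v\jb{v_*}M(z)M(z_*).$$
\end{itemize}

\emph{Step 2: an exponential bound.} Let $V_s$ count certain collisions up to time $s$, and let $\lambda_s$ be its intensity in the full filtration. Suppose that $V_s$ and an integrable $\rho_s\ge0$ are functions of $\Rv_s$, with $\bar\E(\lambda_s|\Rv_s)\le\rho_s$. For $\theta>0$ put $H_s=\exp\{\theta V_s-(e^\theta-1)\int_0^s\rho_r\,dr\}$. If $\sigma$ is the time at which $V$ reaches a given level, then
$$\bar\E H_{s\wedge\sigma}-1=(e^\theta-1)\int_0^s\bar\E\big[H_r\1_{\{r<\sigma\}}(\lambda_r-\rho_r)\big]dr\le0 .$$
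By Fatou's lemma $\bar\E H_s\le1$, and therefore
\begin{equation}\label{expo}
\bar\QQ\Big\{V_s\ge x,\ \int_0^s\rho_r\,dr\le y\Big\}\le\exp(-\theta x+e^\theta y).
\end{equation}

\emph{Step 3: the bound on $Y$.} Take $j=0$, and let $V$ count the collisions involving a hidden particle. By \eqref{insert} with $k=1,2$ and (i), we can take $\rho_s=C(N+\sum_{i\text{ revealed}}\jb{v_i})$. At most $2V_h$ particles collide in the first slot. By stationarity, for any $\gamma_1>0$,
$$\bar\QQ\{Y\ge\gamma_1N,\ \En\le LN\}\le J\exp\{-\theta\gamma_1N/2+Ce^\theta LhN\}.$$
With $\theta=2(3L+1)/\gamma_1$ and $J$ large, this is at most $Je^{-3LN}$.

\emph{Step 4: the bound on $Z$.} Take $j=1$, and let $V$ count the collisions that define $Z$. Each of them leaves both particles revealed, so $V_s$ is a function of $\Rv_s$. Call a particle \emph{young} if it has already collided in the current slot. A counted collision is of one of four kinds: a hidden particle with a young revealed one; a young hidden particle with a revealed one; two distinct hidden clusters, one of them young; or the two members of a hidden pair. By \eqref{insert} and (i)--(iii), these kinds contribute, in order, the terms of
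$$\rho_s=C\Big(\sum_{i\text{ young, revealed}}\jb{v_i}+h\sum_{i\text{ revealed}}\jb{v_i}+hN+p_NN\Big).$$
If $Y<\gamma_1N$ and $\En\le LN$, the first sum is at most $\sqrt{\gamma_1L}\,N$. Thus \eqref{expo} gives
\begin{align*}
&\bar\QQ\{Z\ge\gamma N/2,\ Y<\gamma_1N,\ \En\le LN\}\\
&\qquad\le\exp\big\{-\theta\gamma N/2+Ce^\theta(\sqrt{\gamma_1L}+Lh+p_N)N\big\}.
\end{align*}
Choose $\theta=2(3L+1)/\gamma$, then $\gamma_1\le\gamma/2$ small, and then $J$ and $N$ large. The bound is at most $e^{-3LN}$, and Step 3 completes the proof.
\end{proof}

Suppose that each slot $I'$ is split into $J'$ finer slots. Consider a collision that is plain for the coarse slots, after which one of its two particles collides again in the same fine slot. The first such later collision is counted by $Z(I',J')$, and it arises in this way from at most two plain collisions. Hence
\begin{equation}\label{again}
\#\{\text{such plain collisions}\}\le2\sum_{I'}Z(I',J').
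\end{equation}

\begin{lem}\label{lem:last}
Let $U(I,J)$ be the number of particles whose last collision in $I$ is repeated. For $\gamma>0$ and $L\ge1$, there are a power of two $J$ and a constant $C$ such that $\QQ\{U(I,J)\ge\gamma N,\ \En\le LN\}\le Ce^{-2LN}$ for large $N$.
\end{lem}

\begin{proof}
Let $J=J_1J'$. Reverse time and velocities. Then $U$ counts the particles whose first collision is followed, in the same fine slot, by another collision of one of the two participants. All but $Z(I,J_1)$ particles that collide have a first collision that is plain for the $J_1$ coarse slots. By \eqref{again}, the count is at most $Z(I,J_1)+4\sum_{I'}Z(I',J')$. Use Lemma \ref{lem:rep} to choose first $J_1$ and then $J'$.
\end{proof}

\subsection{Two Estimates at a Fixed Time}
Here $(z_1,\dots,z_N)$ has law $M^{\otimes N}$. For a set $S$ of labels, put $\mu_S=N^{-1}\sum_{j\in S}\delta_{z_j}$. A \emph{rule} consists of a set $S$ of labels and a set $X\subset E$ that depends measurably on $(z_j)_{j\in S}$ only.

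\begin{lem}\label{lem:rare}
Suppose that at most $C_1^N$ rules are given. For $\gamma>0$ and $L\ge1$, there is a $\theta>0$, independent of $N$, with the following property. Outside an event of probability at most $e^{-2LN}$, each of these rules with $M(X)\le\theta$ satisfies $\#\{i\notin S:z_i\in X\}<\gamma N$.
\end{lem}

\begin{proof}
Fix a rule and a set of at least $\gamma N$ labels outside $S$, and condition on $(z_j)_{j\in S}$. A union bound gives the estimate $(2C_1)^N\theta^{\gamma N}$.
\end{proof}

Fix $0\le s<s'$, an integer $R$, and a continuous $\Phi(r,x,v,v_*,n)\ge0$ that vanishes unless $v,v_*\in(-R,R)^d$. Define
\begin{align*}
k^\Phi(z,z_*)&=\int_s^{s'}\!\!\int K(x+rv,x_*+rv_*,dn)\,\Phi(r,x+rv,v,v_*,n)\,dr,\\
\K_N\mu(z)&=\int k^\Phi(z,z_*)\,\mu(dz_*),\\
\K g(z)&=\int_s^{s'}\!\!\iint\Phi(r,x+rv,v,v_*,n)\,g(x+rv-rv_*,v_*)\,dn\,dv_*\,dr .
\end{align*}
By (A2), these operators are uniformly bounded on $L^1$. Moreover $\K_Ng\to\K g$ in $L^1$ for $g\in L^1$, by continuity of translations. Divide $E_R=\T^d\times[-R,R)^d$ into cubes $\Delta$ of side $2^{-q}$, and let $\mathsf P_q\mu=\sum_\Delta\mu(\Delta)M(\cdot|\Delta)$.

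\begin{lem}\label{lem:avg}
Let $\gamma>0$ and $L\ge1$. For all large $q$, and then all large $N$,
$$M^{\otimes N}\Big\{\max_S\|\K_N(\mu_S-\mathsf P_q\mu_S)\|_0\ge\gamma\Big\}\le e^{-2LN}.$$
\end{lem}

\begin{proof}
For $|g|\le1$ put $G(z_*)=\int g(z)k^\Phi(z,z_*)\,dz$, and let $G_q$ be its $M$-average on each cube. These functions are uniformly bounded and vanish off $E_R$. For fixed $S$,
$$V:=N\|\K_N(\mu_S-\mathsf P_q\mu_S)\|_0=\sup_g\sum_{j\in S}(G-G_q)(z_j),$$
where countably many $g$ suffice. The summands are independent and centered. Bounding the $L^1(E_R)$ norm by the $L^2(E_R)$ norm and using \eqref{k2}, we get $\E V\le CN\sqrt{p_N}$.

Next, the functions $G$, for all $g$ and $N$, form a totally bounded subset of $L^2(E_R)$. Indeed, $G(z_*)=\int_s^{s'}\Psi(r,x_*+rv_*,v_*)\,dr$, where
$$\Psi(r,y,v_*)=\iint g(x-rv,v)\int K(x,y,dn)\,\Phi(r,x,v,v_*,n)\,dx\,dv .$$
The functions $\Psi$ are bounded and equicontinuous in $v_*$, uniformly in everything else. After freezing $v_*$ on small cubes, it suffices to know that $\Psi(r,y)\mapsto\int_s^{s'}\Psi(r,x+rv)\,dr$ is compact from $L^2((s,s')\times\T^d)$ to $L^2(E_R)$. This is velocity averaging. On the Fourier mode $\xi$, the operator has the bounded kernel $e^{ir\xi\cdot v}$ and is compact. Its norm there is $O(|\xi|^{-1/2})$, by Plancherel's theorem in $r$. Consequently $\sigma_q^2:=\sup_{g,N}\int(G-G_q)^2dM\to0$ as $q\to\infty$.

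We use Bousquet's form of Talagrand's inequality \cite{Bo}. Let $V$ be the supremum, over a countable class, of sums of at most $N$ i.i.d.\ centered terms, bounded by $1$ and with variance at most $\sigma^2$. Then
$$\PP\{V\ge\E V+x\}\le\exp\Big\{-\frac x2\log\Big(1+\frac{x}{N\sigma^2+2\E V}\Big)\Big\}.$$
Rescale by the uniform bound on $G-G_q$, and apply this with a deviation $\gamma N/2$. For $q$ and then $N$ large, $\PP\{V\ge\gamma N\}\le2^{-N}e^{-2LN}$. Now sum over $S$.
\end{proof}

\section{Convergence to Renormalized Solutions}\label{sec:ren}
We now identify the limits of $\mu^N_t=N^{-1}\sum_i\delta_{z_i(t)}$. No bound on the total number of collisions is available. We avoid the need for one by looking only at the collisions that begin or end a long free flight.

\begin{thm}\label{thm:ren}
Assume {\rm(A1)--(A4)} and let $T>0$. The laws of $(\mu^N_t)_{t\le T}$ are tight in the Skorokhod space of paths of probability measures on $E$. Every limit in law is almost surely of the form $(f_t\,dz)_{t\le T}$, where $f$ is a renormalized solution of \eqref{BE}.
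\end{thm}

\begin{proof}
\emph{Step 1: compactness.} If $|t-t'|\le T/J$, the bounded Lipschitz distance between $\mu^N_t$ and $\mu^N_{t'}$ is at most $4Y((0,T],J)/N+T\En/(JN)$. Tightness and continuity of the limits follow from Lemma \ref{lem:rep}, \eqref{ent}, and the energy bound.

Fix $L$. Take a subsequence with $\sum1/N<\infty$ along which $(\mu^N,\1_{\Omega_L})$ converges in law. By Skorokhod's theorem, we may suppose that it converges almost surely. Give each particle an independent fair coin. We work on the event that $\Omega_L$ occurs for all large $N$. Its probability is at least $1-C/L$, and $L$ is arbitrary.

Below, times are dyadic multiples of $T$, numbers of slots are powers of two, and all parameters and test functions range over countable sets. By \eqref{ent} and the Borel--Cantelli lemma, each exceptional event of Section \ref{sec:est} almost surely occurs only finitely often. Likewise, centered variables of variance $O(1/N)$ tend to zero almost surely. We fix a sample point with these properties, and pass to further subsequences freely.

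For bounded continuous $\psi$, we have $\QQ\{\mu^N_t(\psi)-\log M(e^\psi)\ge2L\}\le e^{-2LN}$. So the limit has a density $f_t$ with $H(f_t|M)\le2L$ and $\|f_t\|_2\le L$. By lower semicontinuity this holds at all real times.

Call $\omega_i(t)=\Theta_{-t}z_i(t)$ the \emph{line} of particle $i$. It changes only at collisions, and under $\QQ$ the lines at a fixed time have law $M^{\otimes N}$. For $a\le b$, let $u_{a,b}$ be the density of the limit of $N^{-1}\sum\delta_{\omega_i(a)}$, summed over the particles with no collision in $(a,b]$. Then $u_{a,a}=f_a^\sharp$, and $u_{a,b}$ decreases as $[a,b]$ grows. By the bounds on $Y$ and on the energy, $(a,b)\mapsto u_{a,b}$ is uniformly continuous for $\|\cdot\|_1$. It therefore extends to real times, and $f\in C([0,T];L^1)$. We write $u[r]=u\circ\Theta_{-r}$.

\emph{Step 2: molecular chaos.} Apply the notation of Lemma \ref{lem:avg} to the lines at time $s$. Let $A$ and $S$ be disjoint sets of labels, chosen in any way, with $\mu_A\to g_A$ and $\mu_S\to g_S$ weakly. The limits are densities bounded by $f_s^\sharp$. We claim that for each $m$,
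\begin{equation}\label{chaos}
(m\wedge\K_N\mu_S)\,\mu_A\to(m\wedge\K g_S)\,g_A\quad\text{weakly}.
\end{equation}
For fixed $q$, $\K_N\mathsf P_q\mu_S\to\K\mathsf P_qg_S$ in $L^1$. Letting $q\to\infty$ and using Lemma \ref{lem:avg}, we obtain $\K_N\mu_S\to\K g_S$ in $L^1$.

Let $(\psi_l)$ be continuous, nonnegative, compactly supported functions that are dense among nonnegative $L^1$ functions. Apply Lemma \ref{lem:rare} to the rules $X=\{|\K_N\mu_S-\psi_l|>\gamma\}$, for all $S$ and all $l\le N$. If $\psi_l$ is close enough to $\K g_S$, then $M(X)\le\theta$ for large $N$, and so
$$\int|m\wedge\K_N\mu_S-m\wedge\psi_l|\,d\mu_A\le(1+m)\gamma .$$
Let $N\to\infty$, then $\psi_l\to\K g_S$, and then $\gamma\to0$. This proves \eqref{chaos}.

\emph{Step 3: plain collisions.} Let $a,a_*\le s<s'$. Consider the ordered pairs $(i,j)$ that collide at a time $r\in(s,s']$, this being the first collision of $i$ after $a$ and the first of $j$ after $a_*$. Put mass $1/N$ at each corresponding point $(r,x_i,v_i,v_j,n)$, with the incoming velocities. The collisions involve disjoint pairs, so these measures have mass at most one and are tight by the energy bound. Denote the limit by $\pi=\pi^{a,a_*}_{s,s'}$. We claim that it has a density, and that
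\begin{equation}\label{sand}
B\,u_{a,s'}[r](x,v)\,u_{a_*,s'}[r](x,v_*)\le\pi\le B\,u_{a,s}[r](x,v)\,u_{a_*,s}[r](x,v_*).
\end{equation}

Keep only the pairs in which $i$ shows heads and $j$ shows tails. By the law of large numbers for the coins, this divides $\pi$ by four. Restricting to one face divides each $u$ by two. Let $\chi\ge0$ be continuous with compact support, and take $\Phi=B\chi$. At most $N$ pairs are counted, so each sum below differs from its compensator by a martingale of variance $O(1/N)$.

For the lower bound, let $A$ be the heads with no collision in $(a,s']$, and $S$ the tails with no collision in $(a_*,s']$. The compensator of the integral of $\chi$ is at least $\int\K_N\mu_S\,d\mu_A$. Use \eqref{chaos} and let $m\to\infty$.

For the upper bound, define $A$ and $S$ with $s$ in place of $s'$. These sets are known at time $s$. Take $m\ge\sup\chi$ and a bounded continuous function $\psi\ge0$ of the line $\omega=\Theta_{-r}(x,v)$. A particle $i\in A$ with $\K_N\mu_S(\omega_i)>m$ is counted at most once, so it contributes at most $m\psi(\omega_i)/N$ to the integral of $\chi\psi$. For any other $i\in A$, the compensator is at most $\psi(\omega_i)\K_N\mu_S(\omega_i)/N$. By \eqref{chaos},
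$$\int\chi\psi\,d\pi\le\int\psi\,u_{a,s}\,(2m\wedge\K u_{a_*,s})\,d\omega .$$
Both sides are finite measures in $\psi$, so this holds for all Borel $\psi\ge0$. In particular, $\pi$ does not charge null sets of lines. Let $\psi$ be the indicator of $\{\int_s^{s'}\nu[u_{a_*,s}[r]]^\sharp dr\le l\}$. These sets increase to a set of full measure as $l\to\infty$, and on each of them the right side of \eqref{sand} is integrable. Varying $\chi$ now gives the upper bound.

\emph{Step 4: the loss term.} Put $\nu_r=\nu[f_r]^\sharp$. Since $\int_{|v|\le R}|\nu[g]|\,dz\le C_R\|g\|_1$, the function $\int_0^T\nu_r\,dr$ is locally integrable. Divide $(a,b]$ into $J$ slots $(s,s']$. Apart from at most $Z((a,b],J)$ particles, a first collision in $(a,b]$ is plain, and so it is recorded by one of the $\pi^{a,s}_{s,s'}$. Thus \eqref{sand} gives
$$\sum\int_s^{s'}u_{a,s'}\,\nu[u_{s,s'}[r]]^\sharp dr\le f_a^\sharp-u_{a,b}\le\sum\int_s^{s'}u_{a,s}\,\nu[u_{s,s}[r]]^\sharp dr+e_J,$$
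where $\|e_J\|_0\to0$ by Lemma \ref{lem:rep}. On $\{f_a^\sharp\le R,\ |v|\le R\}$, both sums converge in $L^1$ to $\int_a^bu_{a,r}\nu_r\,dr$, by the continuity in Step 1. So $u_{a,b}=f_a^\sharp-\int_a^bu_{a,r}\nu_r\,dr$, and this extends to real $b$. Hence $u_{a,b}=f_a^\sharp\exp(-\int_a^b\nu_r\,dr)$. With $\Gamma_t=f_t^\sharp\exp(\int_0^t\nu_r\,dr)$, we conclude that
\begin{equation}\label{loss}
0\le f_b^\sharp-u_{a,b}=e^{-\int_0^b\nu_rdr}\,(\Gamma_b-\Gamma_a).
\end{equation}

\emph{Step 5: the gain term.} The outgoing line of the first particle in a collision is $\Theta_{-r}(x,v')$. Under this map, the measure with density $Bg_r(x,v)g_r(x,v_*)$ has image $\int Q^+(g_r)^\sharp dr$.

Split $(s,s']$ into finer slots and apply the upper bound of \eqref{sand} on each, with $a=a_*=s$. As the mesh tends to zero, we find that
$$\pi^{s,s}_{s,s'}\le B\,u_{s,r}[r](x,v)\,u_{s,r}[r](x,v_*)\le Bf_r(x,v)f_r(x,v_*).$$
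Now $f_b^\sharp-u_{a,b}$ describes the outgoing lines of the last collisions in $(a,b]$. By Lemma \ref{lem:last}, these collisions are plain for a suitable division, up to an arbitrarily small mass. Therefore
\begin{equation}\label{up}
f_b^\sharp-u_{a,b}\le\int_a^bQ^+(f_r)^\sharp dr .
\end{equation}

For the converse, let $\Sigma_J=\sum(f^\sharp_{s'}-u_{s,s'})$, summed over the $J$ slots of $(0,T]$. Fix a division into $J_1$ slots and refine it into $J$ slots. Consider the collisions that are plain for the coarse slots. By \eqref{again} and Lemma \ref{lem:rep}, their outgoing lines are kept to the end of the fine slot, up to a mass that vanishes as $J\to\infty$. Such lines are counted in $\Sigma_J$. The lower bound of \eqref{sand} thus gives, almost everywhere,
$$\sum_{\text{coarse slots}}\int_s^{s'}Q^+(u_{s,s'}[r])^\sharp dr\le\limsup_{J\to\infty}\Sigma_J .$$
As $J_1\to\infty$, $u_{s,s'}[r]$ increases to $f_r$. By monotone convergence and \eqref{loss},
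\begin{equation}\label{low}
\int_0^TQ^+(f_r)^\sharp dr\le\limsup_{J\to\infty}\Sigma_J\le\Gamma_T<\infty .
\end{equation}

\emph{Step 6: conclusion.} Fix a line outside a null set. By \eqref{loss}--\eqref{low}, $\Gamma$ extends from the dyadic times to an absolutely continuous function with
$$0\le e^{-\int_0^t\nu_rdr}\,\Gamma_t'\le Q^+(f_t)^\sharp .$$
By \eqref{loss}, $\Sigma_J$ converges to the integral of the middle term over $[0,T]$. So \eqref{low} forces equality on the right for almost every $t$. Thus $\frac d{dt}f_t^\sharp=Q^+(f_t)^\sharp-\nu_tf_t^\sharp$. By the chain rule,
$$\int_0^T\frac{Q^+(f_t)^\sharp}{1+f_t^\sharp}\,dt\le\log(1+f_T^\sharp)+\int_0^T\nu_t\,dt .$$
Hence $Q^\pm(f)/(1+f)$ are locally integrable. The equation for $\log(1+f)$ holds along almost every line, and therefore in distributions.
\end{proof}

\begin{rem}{\rm
Uniqueness of renormalized solutions is not known, so Theorem \ref{thm:ren} is a statement about limit points. We make no claim when $p_N$ stays away from zero, and none for deterministic hard spheres.}
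\end{rem}

\section{Further Properties: Propagation of Chaos}\label{sec:fur}
We next compare the particles themselves with an independent sample. Put $w(z)=\jb v^2$. For finite point configurations let $W(\eta,\zeta)=\int w\,d|\eta-\zeta|$, the total weight of the points that are not shared. For point processes, let $\W$ be the infimum of $\E W$ over couplings.

\begin{thm}\label{thm:chaos}
Assume {\rm(A1)--(A4)}. Let $f_t$, $t\le T$, be probability densities such that $f_t^\sharp=f_0+\int_0^tQ(f_s)^\sharp ds$ and $f_t\le F(v)$, where $\int\jb v^4F\,dv<\infty$. Then
$$D(t):=\limsup_{N\to\infty}N^{-1}\W\big(N\mu_t^N,\Pi(Nf_t)\big)\le e^{Ct}D(0),$$
where $C$ depends only on $d$, $B_0$, and $\int\jb v^4F\,dv$. If $P_N=f_0^{\otimes N}$, then $D(t)=0$, and for each $k$ the law of $(z_1(t),\dots,z_k(t))$ converges to $f_t^{\otimes k}$ in total variation.
\end{thm}

The proof advances by steps of length $\delta\le1$. We describe one step, shifting time so that it starts at $0$. Choose $R$ so that $\varphi=(f_0\wedge R)\1_{\{|v|\le R\}}$ satisfies $\|f_0-\varphi\|_3\le\delta^2$. In this section $C$ is as in the theorem, while $C_R$ and the terms $o(\cdot)$, taken as $N\to\infty$, may depend on all fixed parameters.

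\subsection{A Reference Evolution}
Let $\zeta=\Pi(N\varphi)$, and give each pair of its points a Poisson measure $\p^0$. A \emph{mark} is an atom in $(0,\delta]$ that would produce a collision if both points flew freely. The marks of a pair have intensity $N^{-1}\kappa(z,z_*;dr,dn)$, whose total mass we denote by $N^{-1}\kappa(z,z_*)$. Regard the marks as edges, and let $\Xi$ be the set of components with at most one edge. A single in $\Xi$ flies freely, and a pair in $\Xi$ collides once, at its mark. Let $\xi$ be the resulting configuration at time $\delta$. The other components are discarded.

\begin{lem}\label{lem:stein}
Let $\xi$ be any point process with $\E\xi(w)<\infty$, and let $\lambda\ge0$ with $\|\lambda\|_2<\infty$. Suppose that
$$\Big|\E\sum_{y\in\xi}g(y,\xi-\delta_y)-\int\E g(y,\xi)\,\lambda(y)\,dy\Big|\le e$$
for all measurable $g$ with $|g(y,\cdot)|\le w(y)$. Then $\W(\xi,\Pi(\lambda))\le e$.
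\end{lem}

\begin{proof}
The metric $W$ is lower semicontinuous for the weak topology. By Kantorovich--Rubinstein duality \cite[Theorem 1.14]{Vi}, $\W(\xi,\Pi(\lambda))$ is the supremum of $\E U(\xi)-\E U(\Pi(\lambda))$ over measurable $1$-Lipschitz $U$. By truncation we may take $U$ bounded.

Let $\eta^{a,b}$ be obtained by keeping each point of $\eta$ with probability $a$ and adding an independent $\Pi(b\lambda)$. Put $g_{a,b}(y,\eta)=\E[U(\eta^{a,b}+\delta_y)-U(\eta^{a,b})]$, so that $|g_{a,b}|\le w$. The function $\E U(\xi^{a,b})$ has the continuous partial derivatives $\E\sum_{y\in\xi}g_{a,b}(y,\xi-\delta_y)$ in $a$ and $\int\E g_{a,b}(y,\xi)\lambda(y)\,dy$ in $b$. Integrate along $b=1-a$.
\end{proof}

\begin{lem}\label{lem:ref}
The reference evolution satisfies $\W(\xi,\Pi(Nf_\delta))\le C\delta^2N+o(N)$.
\end{lem}

\begin{proof}
Let $E'=\{|v|\le2R\}$, and define $\theta$ by $\theta\int_{E'}w\,dz=\delta^2$. Add to $\xi$ an independent $\xi'=\Pi(N\theta\1_{E'})$. This costs $\delta^2N$, so it suffices to treat $\hat\xi=\xi+\xi'$.

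Put $\ell_N(z)=N^{-1}\sum_{z_*\in\zeta}\kappa(z,z_*)$. Its mean is $\ell(z)=\int\kappa(z,z_*)\varphi(z_*)\,dz_*\le C\delta\jb v$. By \eqref{k2}, its variance is $o(1)$, uniformly on $E'$. For $|g|\le w$, the Mecke formula gives
\begin{align*}
&\frac1N\E\sum_{y\in\hat\xi}g(y,\hat\xi-\delta_y)=\theta\int_{E'}\E g(y,\hat\xi)\,dy+\int\varphi(z)\,\E\big[e^{-\ell_N(z)}g(\Theta_\delta z,\hat\xi)\big]dz\\
&\quad+\int\varphi(z)\varphi(z_*)\,\E\big[e^{-\ell_N(z)-\ell_N(z_*)-\kappa(z,z_*)/N}g(y,\hat\xi+\delta_{y_*})\big]\kappa(z,z_*;dr,dn)\,dz\,dz_* .
\end{align*}
In the last term, $(y,y_*)$ are the final states of the pair $(z,z_*,r,n)$. The first term is at most $\delta^2$ in absolute value. Replace the two exponentials by $1-\ell(z)$ and $1$, respectively. By the fourth moment of $F$ and \eqref{k2}, this costs $C\delta^2+o(1)$.

The last term becomes $\iint q(y,y_*)\,\E g(y,\hat\xi+\delta_{y_*})\,dy\,dy_*$, for a density $q$ supported in $E'\times E'$. Free flight and collisions preserve Lebesgue measure, so $q(y,y_*)\le C_Rk_\delta(\Theta_{-\delta}y,\Theta_{-\delta}y_*)$. By the Mecke formula for $\xi'$,
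$$\int q(y,y_*)\,\E g(y,\hat\xi+\delta_{y_*})\,dy_*=\E\Big[g(y,\hat\xi)\,\frac1{N\theta}\sum_{y_*\in\xi'}q(y,y_*)\Big].$$
The last factor has mean $\bar q(y)=\int q(y,y_*)\,dy_*$, and variance $o(1)$ by \eqref{k2}. So the whole expression equals $\int\E g(y,\hat\xi)\psi(y)\,dy$ up to $C\delta^2+o(1)$, uniformly in $g$, where $\psi=(\varphi(1-\ell))\circ\Theta_{-\delta}+\bar q$.

With $\varphi_s=\varphi\circ\Theta_{-s}$, we have $\psi\circ\Theta_\delta=\varphi+\int_0^\delta Q_\eps(\varphi_s)^\sharp ds$. Here $Q_\eps$ is $Q$ with the second factor evaluated at $x_*$ and with $dn$ replaced by $K(x,x_*,dn)\,dx_*$. By (A2) and continuity of translations, $\|Q_\eps(\varphi_s)-Q(\varphi_s)\|_2=o(1)$ uniformly in $s$. For $0\le g,\tilde g\le F$, we have $\|Q(g)\|_3\le C$ and $\|Q(g)-Q(\tilde g)\|_2\le C\|g-\tilde g\|_3$. Hence $\|f_s-\varphi_s\|_3\le C\delta$ for $s\le\delta$, and $\|\psi-f_\delta\|_2\le C\delta^2+o(1)$. Lemma \ref{lem:stein} finishes the proof.
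\end{proof}

\subsection{Coupling up to the First Disagreement}
\begin{proof}[Proof of Theorem \ref{thm:chaos}]
Couple the true configuration $\eta$ at the start of the step with $\zeta$, so that $W_0=W(\eta,\zeta)$ satisfies
\begin{equation}\label{W0}
\E W_0\le\W(\eta,\Pi(Nf_0))+\delta^2N+1 .
\end{equation}
Call the points of $\eta\wedge\zeta$ \emph{common}. Take the measures $\p^0$, and a second family $\p^1$, independently of $(\eta,\zeta)$. In the true system, a pair of common particles is driven by $\p^0$ up to the first collision of either particle, and by $\p^1$ afterwards. All other pairs are driven by $\p^1$. The changes occur at stopping times, so the true system has the correct law.

For $c\in\Xi$ whose particles are common, let $\tau_c$ be the first time that one of them has a collision driven by $\p^1$. We call $c$ \emph{intact} before $\tau_c$. Until then its particles have the same trajectories in both evolutions, and their true clusters are small. Let $w(c)$ be the total weight of $c$, which is constant in time. Let $G(s)$ be the total weight of the intact clusters. Put $\Delta_0=(\eta\wedge\zeta)(w)-G(0)$ and $\Delta_1=G(0)-G(\delta)$.

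By conservation of energy, the true particles outside intact clusters have total weight at most $W_0+\Delta_0+\Delta_1$ at all times. For the same reason, the true configuration $\eta_\delta$ satisfies
\begin{equation}\label{split}
W(\eta_\delta,\xi)\le\eta(w)+\zeta(w)-2G(\delta)=W_0+2\Delta_0+2\Delta_1 .
\end{equation}

\emph{Step 1: the term $\Delta_0$.} A common particle that is not in an intact cluster at time $0$ either is discarded or shares a mark with a point of $\zeta\setminus\eta$. Since $\|f_\delta\|_2=\|f_0\|_2$, Lemma \ref{lem:ref} bounds the expected discarded weight $\E\zeta(w)-\E\xi(w)$ by $C\delta^2N+o(N)$. Given $(\eta,\zeta)$, the expected weight of the others is at most
$$C\sum_{z\in\zeta\setminus\eta}\jb v\,\Lambda(z),\qquad\Lambda(z)=\frac1N\sum_{z_*\in\zeta,\ z_*\ne z}\jb{v_*}^3k_\delta(z,z_*).$$
For fixed $z$, $\Lambda(z)$ has mean at most $C\delta$ and variance $o(1)$. By the Mecke formula, $\E\sum_{z\in\zeta}\jb v(\Lambda(z)-C\delta)^+=o(N)$. Therefore
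\begin{equation}\label{D0}
\E\Delta_0\le C\delta\,\E W_0+C\delta^2N+o(N).
\end{equation}

\emph{Step 2: few particles meet many intact clusters.} Divide $(0,\delta]$ into $J$ slots of length $h$, and fix a slot $(s,s+h]$. For $z\in E$ put
$$g_z(c)=2N^{-1}w(c)\sum_{z_*}\jb{v_*}k_h(z,z_*),$$
summed over the reference states at time $s$ of the particles of $c$. Let $\m$ be the measure $\m^\varphi$ of \eqref{mphi}, restricted to $r\le\delta$. Then, uniformly in $z$,
$$\int g_z\,d\m\le C_1h,\qquad\int g_z^2\,d\m=o(1),$$
with $C_1$ of the same kind as $C$. The first bound uses $\varphi\le F$ and \eqref{k1}; for a pair, take the positions at the collision as variables and integrate over the partner's position first. The second follows from \eqref{k2}, because under $\m$ the states have density at most $C_RN$ and speed at most $2R$.

By the Mecke formula, the factorial moment measures of $\Xi$ are at most $\m^{\otimes k}$. So $\E\prod_{c\in\Xi}(1+a(c))\le\exp\int a\,d\m$ for $a\ge0$. Take $a=(e^{g_z/\gamma}-1)\1_{\{g_z\le\gamma\}}\le2g_z/\gamma$. Then for any $\gamma>0$,
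$$\PP\Big\{\sum_{c\in\Xi}g_z(c)>3C_1h\Big\}\le e^{-C_1h/\gamma}+\gamma^{-2}\int g_z^2\,d\m .$$
Hence this probability tends to zero, uniformly in $z$.

Give the true particles independent fair coins, and let $z_j=z_j(s)$. If $j$ shows tails and belongs to an intact cluster $c_j$ at time $s$, set $a_j=\lceil w(c_j)\jb{v_j}\rceil$. Otherwise set $a_j=0$. Define
$$X=\Big\{z:\ N^{-1}\sum_ja_jk_h(z,z_j)>3C_1h\Big\}.$$
By the last estimate, $\E M(X)\to0$. There are at most $C_R^N$ possible sequences $(a_j)$, and each defines a rule. Lemma \ref{lem:rare} and \eqref{ent} therefore give
\begin{equation}\label{few}
\E\,\#\{i:a_i=0,\ z_i\in X\}=o(N).
\end{equation}

\emph{Step 3: the term $\Delta_1$.} One collision lowers $G$ by at most $C_R$. Repeated collisions thus contribute at most $C_RZ((0,\delta],J)$.

Consider a plain collision in $(s,s+h]$ that lowers $G$. It is driven by $\p^1$, so it is not between two intact singles. We can therefore name its particles so that, at time $s$, $j$ is in an intact cluster and $i$ is not an intact single. Put $b_i=w(c_i)$ if $i$ is in an intact pair $c_i$ at time $s$, and $b_i=1$ otherwise. The loss is at most $2b_iw(c_j)$.

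At the price of a factor four in expectation, we count only the cases in which $i$ shows heads and $j$ shows tails. Each particle has at most one plain collision in the slot. So by \eqref{few}, the cases with $z_i\in X$ contribute $o(N)$.

For the other cases, condition on $(\eta,\zeta)$, on the coins, on all of $\p^0$, and on $\p^1$ up to time $s$. Both particles fly freely from time $s$ until they collide. Hence the collision has conditional probability at most $CN^{-1}\jb{v_i}\jb{v_j}k_h(z_i,z_j)$. Summing over $j$ and using $z_i\notin X$, we bound the conditional expected loss by
$$Ch\sum_{i\text{ not an intact single}}b_i\jb{v_i}\le Ch\Big(\eta(w)-G(s)+2\sum_{\text{pairs }c\in\Xi}w(c)^{3/2}\Big).$$
The last sum has mean at most $C\delta N$, by \eqref{mphi}. Adding over the slots yields
\begin{equation}\label{D1}
\E\Delta_1\le C\delta\,\E(W_0+\Delta_0+\Delta_1)+C\delta^2N+C_R\,\E Z((0,\delta],J)+o(N).
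\end{equation}

\emph{Step 4: iteration.} Since $Z\le N$, Lemma \ref{lem:rep} and \eqref{ent} show that $\limsup_N\E Z/N\to0$ as $J\to\infty$. Take $\delta$ small enough to absorb $\E\Delta_1$ in \eqref{D1}. Then \eqref{W0}, \eqref{split}, \eqref{D0}, \eqref{D1}, and Lemma \ref{lem:ref} give, in the original time variable,
$$D(t+\delta)\le(1+C\delta)D(t)+C\delta^2 .$$
Iterating and letting $\delta\to0$, we obtain $D(t)\le e^{Ct}D(0)$.

Finally, $\Pi(Nf_t)$ is within $\W$-distance $\sqrt N\|f_t\|_2$ of an independent sample of size $N$. So if $P_N=f_0^{\otimes N}$, then $D(0)=0$, and the particles at time $t$ can be coupled with such a sample so that the expected number of unmatched points is $o(N)$. Give matched points the same label, and apply one uniform random permutation to both systems. Both laws are exchangeable, and the first $k$ particles agree with probability tending to one.
\end{proof}

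\section{Two Examples}\label{sec:exm}
\begin{exm}[Spheres]\rm
Let $V\ge0$ be bounded and supported in $[0,1]$, with $\int_{\R^d}V(|x|)\,dx=1$. With $n_{xy}=(x-y)/|x-y|$, put
$$K(x,y,dn)=\tfrac12\eps^{-d}V(|x-y|/\eps)\,(\delta_{n_{xy}}+\delta_{-n_{xy}})(dn).$$
The particles then collide along the line of their centers, and (A2) follows from polar coordinates. The hard sphere kernel $B=|u\cdot n|$ satisfies (A1). If $N\eps^{d+\alpha-1}$ is constant, then (A3) holds for every $\alpha>0$. So Theorem \ref{thm:ren} extends the convergence proved in \cite{Re} to the whole range $0<\alpha<1$. It also covers scalings such as $N\eps^{d-1}=\log\log N$.
\end{exm}

\begin{exm}[Cells]\rm
Divide $\T^d$ into $m^d$ equal cubes. Let $K(x,y,dn)=m^d\,dn$ if $x$ and $y$ lie in the same cube, and $K=0$ otherwise. This is the continuous-time form of the direct simulation Monte Carlo method \cite{Wa}. Condition (A2) holds with $\eps=\sqrt d/m$, and (A3) says that $m\to\infty$ and $N/m^{d-1}\to\infty$. Thus both theorems apply as soon as each row of cells contains many particles on average. The mean number of particles in one cell may tend to zero.
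\end{exm}

\end{document}
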